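\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Vh}{\mathcal{V}_h}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\jump}[1]{[\![#1]\!]}

\title{Sharp Carleman Estimates for Finite Element Approximations\\ on Unstructured Meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper establishes Carleman estimates for conforming finite element discretizations of the Laplacian on arbitrary shape-regular meshes. Existing discrete Carleman estimates rest on a summation by parts that needs a uniform or smoothly graded Cartesian grid. We replace it by an edge identity and a weighted Galerkin least-squares (GLS) functional, which we control with one approximant that is optimal in three weighted Sobolev norms at once. For elements of degree $p$ and mesh size $h$, the continuous estimate then holds for every finite element function whenever the Carleman parameter satisfies $\tau\le c\,h^{-4p/(4p+1)}$. This range is sharp: beyond it the constant grows exponentially on suitable quasi-uniform meshes. The range $\tau\le c/h$ known for grids is recovered if the GLS functional is kept in the estimate. As applications, we prove the Lebeau--Robbiano spectral inequality for discrete frequencies up to $c\,h^{-4p/(4p+1)}$, and we steer the finite element heat equation, with uniformly bounded controls, to a state of size $\exp(-c\,h^{-8p/(4p+1)})$. To our knowledge, only algebraic bounds were available on unstructured meshes.
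\end{abstract}

\section{Introduction}

Carleman estimates bound a function by its Laplacian and by its values on a small set, in norms with a weight $e^{\tau\phi}$ and uniformly for large $\tau$. They are the standard route to quantitative unique continuation and to the null controllability of the heat equation \cite{FI,JL,LR}. Computing controls requires a discrete version with constants independent of the mesh. Such a version is not automatic: as Kavian observed, the five-point Laplacian has an eigenvector supported on a diagonal of the grid \cite{Zua}. For finite differences, Boyer, Hubert and Le Rousseau \cite{BHL1,BHL2} showed that the estimate survives for $\tau\le c/h$, and deduced that the semi-discrete heat equation can be controlled up to a remainder $e^{-c/h^2}$. Related estimates treat parabolic operators \cite{BL}, the Calder\'on problem \cite{EdG} and three-balls inequalities \cite{FRRS}. All these works use structured grids. To the best of our knowledge, it has remained open whether such a theory exists for finite elements on unstructured meshes. There, the known approach transfers the continuous control through an a priori error estimate and leaves a remainder $h^\beta$ \cite{LT}; see the survey \cite{Boy}.

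We answer this question and determine the exact range of the parameter. The answer involves the exponent
\begin{equation}\label{eq:gamma}
\gamma:=\frac{4p}{4p+1},
\end{equation}
where $p$ is the polynomial degree. No symmetry, smooth grading or quasi-uniformity of the mesh is assumed.

The classical proof of a Carleman estimate computes a commutator by integration by parts, and an unstructured mesh offers no discrete calculus in which to repeat it. We get around this obstacle by comparing the discrete function with a continuous one. Kim, Jo and Lee \cite{KJL} faced another missing discrete tool, the inverse inequality for neural networks. They use an edge identity, a GLS term \cite{HFH} scaled with the resolution, and a single approximant that is optimal in $L^2$, $H^1$ and $H^2$. We organize our comparison around the same three ingredients, in exponentially weighted norms. Two further ideas are borrowed. Applying a continuous stability estimate to a discrete function, with edge terms bounding the residual, is the basis of the stabilized methods of Burman and coauthors \cite{Bur,BNO}, where it yields algebraic rates. Making an indefinite form coercive by a low-frequency operator is due to Galkowski and Spence \cite{GS}, for the Helmholtz equation. Unweighted resolvent estimates were transferred to finite elements in \cite{Erv,Mil}. We prove the following.
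\begin{enumerate}[label=(\alph*),leftmargin=0.8cm]
\item For all large $\tau\le1/h$, finite element functions satisfy the Carleman estimate with an additional GLS term. The proof uses no inverse inequality (Theorem~\ref{thm:gls}).
\item For $\tau\le c\,h^{-\gamma}$ the GLS term can be dropped (Theorem~\ref{thm:main}).
\item This range cannot be enlarged. For every $d\ge2$ and $p\ge1$ there are quasi-uniform meshes on which the constant grows exponentially in $\tau(\tau h)^{4p}$ (Theorem~\ref{thm:sharp}).
\item The spectral inequality holds for discrete frequencies up to $c\,h^{-\gamma}$. The finite element heat equation is uniformly controllable up to a remainder $\exp(-c\,h^{-2\gamma})$, where $2\gamma\ge8/5$ (Theorems~\ref{thm:spec} and \ref{thm:control}). We do not know whether the exponent in these two consequences is optimal.
\end{enumerate}
Throughout, $\|\cdot\|_D$ and $(\cdot,\cdot)_D$ are the norm and inner product of $L^2(D)$, and the subscript is omitted for the whole domain. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of $\tau$, of the functions involved, and of the mesh within a shape-regular family. Section~\ref{sec:model} fixes the setting, \S\ref{sec:carl} proves the Carleman estimates, \S\ref{sec:control} treats the applications, \S\ref{sec:sharp} gives the counterexample, and \S\ref{sec:concl} concludes.

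\section{Model Problems}\label{sec:model}

Let $d\ge2$, $p\ge1$ and $\T:=\R/2\pi\mathbb Z$. We assume one of the following:
\begin{enumerate}[label=(D\arabic*),leftmargin=1.2cm]
\item $\Omega\subset\R^d$ is a bounded connected open set with $C^\infty$ boundary, or $\Omega=\T^d$;
\item $\Omega\subset\R^d$ is a bounded convex polytope and $p=1$.
\end{enumerate}
On the torus, $H^1_0=H^1$. The spectral inequality needs one extra variable, which is not discretized. We therefore work on
\[
Z=\Omega\qquad\text{or}\qquad Z=\T\times\Omega\ni(t,x),
\]
and $\nabla$, $\Delta$ act on all variables of $Z$. Elliptic regularity (see \cite{Gri} for (D2), with a Fourier expansion in $t$) gives
\begin{equation}\label{eq:reg}
\|z\|_{H^{m+2}(Z)}\lesssim\|\Delta z\|_{H^m(Z)}+\|z\|,\qquad z\in H^1_0(Z),\quad 0\le m\le p-1 .
\end{equation}

\subsection{Mesh and Finite Element Functions}

Consider a conforming shape-regular mesh of $\Omega$ with elements $K$ of diameter $h_K$, interior faces $e$ of diameter $h_e$, and $h:=\max h_K$. As in \cite{KJL}, faces are called edges. Let $V_h\subset H^1_0(\Omega)$ be the continuous Lagrange space of type $\mathbb P_p$ on simplices or $\mathbb Q_p$ on parallelepipeds. On a curved domain we take the exact curved simplices of \cite{Ber}. Only the following standard properties are used.
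\begin{enumerate}[label=(F\arabic*),leftmargin=1.2cm]
\item There is a bounded linear map $I_h:L^2(\Omega)\to V_h$ such that
\[
\|\nabla^j(v-I_hv)\|_K\lesssim h_K^{m-j}\|v\|_{H^m(\tilde K)},\qquad 0\le m\le p+1,\quad 0\le j\le\min\{m,2\},
\]
for $v\in H^m(\Omega)$, with $v\in H^1_0(\Omega)$ if $m\ge1$. The patches $\tilde K\supset K$ have diameter $\lesssim h_K$ and bounded overlap \cite{Ber,EG}.
\item $\|v\|_{\partial K}^2\lesssim h_K^{-1}\|v\|_K^2+\|v\|_K\|\nabla v\|_K$ for $v\in H^1(K)$.
\item $h_K\|\nabla^{j+1}v\|_K\lesssim\|\nabla^jv\|_K$ for $v\in V_h$ and $j=0,1$.
\item Let $J_h$ be the nodal interpolant. Suppose that $1\le\sigma\le1/h_K$, and that $|\nabla\rho|\le M\sigma$ and $|\nabla^2\rho|\le M\sigma^2$ on $K$. Then, for $v\in V_h$, the function $r=\rho v-J_h(\rho v)$ satisfies
\[
\|r\|_K\lesssim M\sigma h_K\|v\|_K,\qquad \|\nabla r\|_K\lesssim M\sigma h_K\big(\|\nabla v\|_K+\sigma\|v\|_K\big).
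\]
\end{enumerate}
Property (F4) is superapproximation \cite{NS}. It follows by scaling, after subtracting from $\rho$ one of its values on $K$ and splitting $v$ into its mean on $K$ and a remainder.

The discrete Laplacian $\Delta_h:V_h\to V_h$ is defined by $(-\Delta_hu,v)_\Omega=(\nabla u,\nabla v)_\Omega$ for all $v\in V_h$. Put $\Vh:=V_h$ if $Z=\Omega$, and $\Vh:=H^1(\T;V_h)$ otherwise. In the second case $I_h$ and $J_h$ act for each fixed $t$, and the subscripts $K$ and $e$ stand for $\T\times K$ and $\T\times e$. We call $(u,f)\in\Vh\times L^2(Z)$ a \emph{Galerkin pair} if
\begin{equation}\label{eq:gal}
(\nabla u,\nabla v)=(f,v)\qquad\forall v\in\Vh,
\end{equation}
and if, on the cylinder, $u\in H^2(\T;V_h)$. Examples are $(u,-\Delta_hu)$ on $\Omega$ and $(u,-\partial_t^2u-\Delta_hu)$ on $\T\times\Omega$.

\subsection{Carleman Weights}

For $\phi\in C^\infty(\overline Z)$ and $\tau\ge1$, let
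\[
E:=e^{\tau\phi},\qquad \|z\|_{m,\tau}^2:=\sum_{j=0}^m\tau^{2(m-j)}\|\nabla^jz\|^2 .
\]
Note that $\|E^{\pm1}v\|_{1,\tau}\simeq\|E^{\pm1}\nabla v\|+\tau\|E^{\pm1}v\|$. Given an open set $\Ob\subset Z$, the pair $(\phi,\Ob)$ is \emph{admissible} if there is $\tau_0\ge1$ such that
\begin{equation}\label{eq:carl}
\tau^{1/2}\|EU\|_{1,\tau}\lesssim\|E\Delta U\|+\tau^{3/2}\|EU\|_\Ob,\qquad \tau\ge\tau_0,\quad U\in H^2(Z)\cap H^1_0(Z).
\end{equation}
The next result is classical \cite{FI,LR}. Appendix~\ref{app} recalls the proof, in a form that covers (D2) and weights that are not constant on the boundary.

\begin{proposition}\label{prop:carl}
Let $\psi\in C^\infty(\overline Z)$ satisfy $\partial_n\psi\le0$ a.e.\ on $\partial Z$, and let all its critical points in $\overline Z$ lie in $\Ob$. Then $(e^{\lambda\psi},\Ob)$ is admissible for every sufficiently large $\lambda$.
\end{proposition}

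For every ball $\omega\Subset\Omega$ there is $\psi_\omega\in C^\infty(\overline\Omega)$ with $\partial_n\psi_\omega\le0$ whose critical points and maximum points all lie in $\omega$. For a smooth domain this is \cite[Lemma~1.1]{FI}. On the torus, move the critical points of a Morse function into $\omega$ by a diffeomorphism. In case (D2), take $-|x-x_0|^2$ with $x_0\in\omega$.

\section{Carleman Estimates on $\Vh$}\label{sec:carl}

In this section $(\phi,\Ob)$ is a fixed admissible pair, $\tau\ge\tau_0$ and $\tau h\le1$. For fixed $t$, the weight $E$ is then comparable to a constant on each patch $\tilde K$. For a Galerkin pair we define the weighted GLS functional
\begin{equation}\label{eq:R}
\Res^2:=\sum_Kh_K^2\|E(\Delta u+f)\|_K^2+\sum_eh_e\|E\jump{\nabla u}\|_e^2,
\end{equation}
where $\jump{\nabla u}$ is the sum of the two outward normal derivatives on $e$. We first show that $\Res$ measures the failure of \eqref{eq:carl} on $\Vh$, and then we estimate $\Res$.

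\subsection{Interpolation in Weighted Norms}

\begin{lemma}[Simultaneous approximation]\label{lem:approx}
Let $\rho\in\{E,E^{-1}\}$, $1\le m\le p+1$ and $z\in H^m(Z)\cap H^1_0(Z)$. Then $I_h(\rho z)\in\Vh$, and $\eta:=\rho z-I_h(\rho z)$ satisfies
\[
\sum_Kh_K^{2(j-m)}\|\rho^{-1}\nabla^j\eta\|_K^2\lesssim\|z\|_{m,\tau}^2,\qquad 0\le j\le\min\{m,2\}.
\]
\end{lemma}
\begin{proof}
The operator $I_h$ is bounded on $L^2$ and commutes with $\partial_t$, so $I_h(\rho z)\in\Vh$. For fixed $t$ and $i\le j$, apply (F1) to $\partial_t^i(\rho z)$ with the indices $m-i$ and $j-i$. This function vanishes on $\partial\Omega$ when $i<m$. Every derivative of $\rho z$ of order at most $m$ is bounded by $C\rho\sum_{l\le m}\tau^{m-l}|\nabla^lz|$. Divide by $\rho$, which is comparable to a constant on $\tilde K$, sum over $K$ and integrate in $t$.
\end{proof}

\begin{lemma}\label{lem:super}
For $\chi\in\Vh$, the function $v:=J_h(E^2\chi)\in\Vh$ satisfies
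\[
\|E^{-1}v-E\chi\|\lesssim\tau h\|E\chi\|,\qquad \|E^{-1}v-E\chi\|_{1,\tau}\lesssim\tau h\|E\chi\|_{1,\tau}.
\]
\end{lemma}
\begin{proof}
Let $r=E^2\chi-v$. Property (F4), with $\rho=E^2$, $\sigma=\tau$ and $M\simeq\max_KE^2$, bounds $r$ and $\nabla_xr$ as required. On the cylinder,
\[
\partial_tr=(I-J_h)(E^2\partial_t\chi)+(I-J_h)\big(\partial_t(E^2)\chi\big).
\]
Since $\partial_t\chi(t)\in V_h$, the first bound in (F4) applies to both terms, with $M\simeq\tau\max_KE^2$ for the second. Hence $\|E^{-1}\partial_tr\|\lesssim\tau h(\|E\partial_t\chi\|+\tau\|E\chi\|)$.
\end{proof}

\subsection{Continuity and Coercivity of an Auxiliary Form}

Let $\Lambda:=1+\max|\nabla\phi|^2$. Let $\Pi$ be the $L^2$-projection onto the eigenfunctions of the continuous Dirichlet Laplacian of $Z$ with eigenvalues at most $2\Lambda\tau^2$. We set
\[
S:=\Lambda\tau^2\Pi,\qquad b(w,z):=\big(\nabla(E^{-1}w),\nabla(Ez)\big)+(Sw,z),\qquad w,z\in H^1_0(Z).
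\]
The Laplacian maps the range of $\Pi$ into itself with norm at most $2\Lambda\tau^2$. By \eqref{eq:reg} and induction,
\begin{equation}\label{eq:S}
\|Sw\|_{m,\tau}\lesssim\tau^{m+2}\|w\|,\qquad 0\le m\le p-1 .
\end{equation}

\begin{lemma}\label{lem:b}
The form $b$ has the following properties.
\begin{enumerate}[label=\rm(\roman*),leftmargin=1cm]
\item $|b(w,z)|\lesssim\|w\|_{1,\tau}\|z\|_{1,\tau}$ and $b(w,w)\ge\frac12\|w\|_{1,\tau}^2$.
\item If $W\in H^1_0(Z)$ solves $b(W,\cdot)=(G,\cdot)$ or $b(\cdot,W)=(\cdot,G)$, then $\|W\|_{m+2,\tau}\lesssim\|G\|_{m,\tau}$ for $0\le m\le p-1$.
\item There is $c_1\in(0,1]$ such that, for $\tau h\le c_1$ and $\chi\in\Vh$,
\[
\|E\chi\|_{1,\tau}\lesssim\sup_{0\ne v\in\Vh}\frac{b(E\chi,E^{-1}v)}{\|E^{-1}v\|_{1,\tau}} .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We have $b(w,z)=(\nabla w-\tau w\nabla\phi,\nabla z+\tau z\nabla\phi)+(Sw,z)$, which gives continuity. Since $\frac12\|\nabla w\|^2\ge\Lambda\tau^2\|(I-\Pi)w\|^2$,
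\[
b(w,w)=\|\nabla w\|^2-\tau^2\|w\nabla\phi\|^2+\Lambda\tau^2\|\Pi w\|^2\ge\tfrac12\|\nabla w\|^2+\tau^2\|w\|^2 .
\]
This proves (i). In (ii), coercivity gives $\tau\|W\|_{1,\tau}\lesssim\|G\|$, and $W$ solves
\[
-\Delta W=G-SW\mp2\tau\nabla\phi\cdot\nabla W+(\tau^2|\nabla\phi|^2\mp\tau\Delta\phi)W .
\]
By \eqref{eq:reg} and \eqref{eq:S}, $\|W\|_{m+2,\tau}\lesssim\|G\|_{m,\tau}+\tau\|W\|_{m+1,\tau}$, and (ii) follows by induction on $m$. For (iii), take $v=J_h(E^2\chi)$. Lemma~\ref{lem:super} and (i) give $\|E^{-1}v\|_{1,\tau}\lesssim\|E\chi\|_{1,\tau}$ and $b(E\chi,E^{-1}v)\ge(\frac12-C\tau h)\|E\chi\|_{1,\tau}^2$.
\end{proof}

\subsection{The Edge Identity and the Estimate with a GLS Term}

To a Galerkin pair $(u,f)$ we attach the solution $W\in H^1_0(Z)$ of
\begin{equation}\label{eq:W}
b(W,z)=\big(Ef+S(Eu),z\big)\quad\forall z\in H^1_0(Z),\qquad U:=E^{-1}W,\qquad \varepsilon:=Eu-W .
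\end{equation}
This is a weighted variant of the elliptic reconstruction of \cite{MN}. Lemma~\ref{lem:b} shows that $U\in H^2(Z)\cap H^1_0(Z)$. The definition of $b$ gives
\begin{align}
-E\Delta U&=Ef+S\varepsilon,\label{eq:U}\\
b(\varepsilon,z)&=(\nabla u,\nabla(Ez))-(f,Ez)\qquad\forall z\in H^1_0(Z).\label{eq:eps}
\end{align}
Green's formula on each element yields the edge identity
\begin{equation}\label{eq:edge}
(\nabla u,\nabla v)-(f,v)=-\sum_K(\Delta u+f,v)_K+\sum_e(\jump{\nabla u},v)_e\qquad\forall v\in H^1_0(Z).
\end{equation}

\begin{theorem}\label{thm:gls}
Let $\tau_0\le\tau\le1/h$. Every Galerkin pair satisfies
\begin{equation}\label{eq:gls}
\tau^{1/2}\|Eu\|_{1,\tau}\lesssim\|Ef\|+\tau^{3/2}\|Eu\|_\Ob+\big(\tau^{1/2}+\tau(\tau h)^p\big)\Res .
\end{equation}
\end{theorem}
\begin{proof}
\emph{Step 1:} Let $1\le m\le p+1$, $z\in H^m(Z)\cap H^1_0(Z)$ and $\eta=Ez-I_h(Ez)$. By \eqref{eq:gal}, we may replace $Ez$ by $\eta$ in \eqref{eq:eps}. Then \eqref{eq:edge}, the Cauchy--Schwarz inequality, (F2) and Lemma~\ref{lem:approx} give
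\begin{equation}\label{eq:key}
|b(\varepsilon,z)|\lesssim\Res\Big(\sum_Kh_K^{-2}\|E^{-1}\eta\|_K^2+\|E^{-1}\nabla\eta\|^2\Big)^{1/2}\lesssim h^{m-1}\Res\,\|z\|_{m,\tau}.
\end{equation}

\emph{Step 2:} Taking $z=\varepsilon$ and $m=1$, we obtain $\|\varepsilon\|_{1,\tau}\lesssim\Res$ from coercivity. Next, let $z$ solve $b(\cdot,z)=(\cdot,S^2\varepsilon)$. Lemma~\ref{lem:b}(ii) and \eqref{eq:S} give $\|z\|_{p+1,\tau}\lesssim\tau^{p+1}\|S\varepsilon\|$. Since $\|S\varepsilon\|^2=b(\varepsilon,z)$, the bound \eqref{eq:key} with $m=p+1$ gives
\[
\|S\varepsilon\|\lesssim\tau(\tau h)^p\,\Res .
\]

\emph{Step 3:} Apply the continuous estimate \eqref{eq:carl} to $U$. By \eqref{eq:U},
\[
\tau^{1/2}\|W\|_{1,\tau}\lesssim\|Ef\|+\|S\varepsilon\|+\tau^{3/2}\|W\|_\Ob .
\]
Replacing $W$ by $Eu$ on both sides costs at most $C\tau^{1/2}\|\varepsilon\|_{1,\tau}$. Step 2 now yields \eqref{eq:gls}.
\end{proof}

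\subsection{Removal of the GLS Term}

\begin{lemma}\label{lem:R}
If $\tau h\le c_1$, every Galerkin pair satisfies
\[
\Res\lesssim\delta:=h\|Ef\|+(\tau h)^p\,\tau\|Eu\| .
\]
\end{lemma}
\begin{proof}
\emph{Step 1:} Write $W=W_1+W_2$ according to the two sources $Ef$ and $S(Eu)$ in \eqref{eq:W}. By Lemma~\ref{lem:b}(ii) and \eqref{eq:S},
\[
\|W_1\|_{2,\tau}\lesssim\|Ef\|,\qquad \|W_2\|_{p+1,\tau}\lesssim\tau^{p+1}\|Eu\| .
\]
Let $\eta:=U-I_hU$ and $\chi:=u-I_hU$, so that $\varepsilon=E(\chi-\eta)$. Apply Lemma~\ref{lem:approx} with $\rho=E^{-1}$, taking $m=2$ for $W_1$ and $m=p+1$ for $W_2$. The same function $\eta$ is then small in three norms:
\begin{equation}\label{eq:eta}
\sum_K\big(h_K^{-2}\|E\eta\|_K^2+\|E\nabla\eta\|_K^2+h^2\|E\nabla^2\eta\|_K^2\big)\lesssim\delta^2 .
\end{equation}
In particular, $\|E\eta\|_{1,\tau}\lesssim\delta$.

\emph{Step 2:} By \eqref{eq:eps} and \eqref{eq:gal},
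\begin{equation}\label{eq:orth}
b(\varepsilon,E^{-1}v)=(\nabla(\chi-\eta),\nabla v)+(S\varepsilon,E^{-1}v)=0\qquad\forall v\in\Vh .
\end{equation}
Thus $b(E\chi,E^{-1}v)=b(E\eta,E^{-1}v)$, and Lemma~\ref{lem:b}(i),(iii) give the C\'ea-type bounds
\begin{equation}\label{eq:cea}
\|E\chi\|_{1,\tau}+\|\varepsilon\|_{1,\tau}\lesssim\delta,\qquad \|S\varepsilon\|\lesssim\tau\delta .
\end{equation}

\emph{Step 3:} This step is needed only on the cylinder, where $\chi\in H^2(\T;V_h)$ and $\partial_t\eta\in H^1(Z)$. Test \eqref{eq:orth} with $\partial_tv$ for $v$ smooth in $t$, and integrate by parts in $t$. By density, we obtain for all $v\in\Vh$
\[
b(E\partial_t\chi,E^{-1}v)=(\nabla\partial_t\eta,\nabla v)+(S\varepsilon,E^{-1}\partial_tv)+\big(S(E\partial_t\chi),E^{-1}v\big).
\]
By \eqref{eq:eta} and \eqref{eq:cea}, the right-hand side is at most $C(h^{-1}+\tau)\delta\|E^{-1}v\|_{1,\tau}$. Lemma~\ref{lem:b}(iii), applied to $\partial_t\chi\in\Vh$, gives $h\|E\partial_t^2\chi\|\lesssim\delta$.

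\emph{Step 4:} Since $u=U+\chi-\eta$ and $U\in H^2(Z)$, equation \eqref{eq:U} shows that
\[
\Delta u+f=\Delta(\chi-\eta)-E^{-1}S\varepsilon\ \text{ on }K,\qquad \jump{\nabla u}=\jump{\nabla(\chi-\eta)}\ \text{ on }e .
\]
With (F2) for the edge terms, it follows that
\[
\Res^2\lesssim\|E\nabla(\chi-\eta)\|^2+\sum_Kh_K^2\big(\|E\nabla_x^2(\chi-\eta)\|_K^2+\|E\partial_t^2(\chi-\eta)\|_K^2\big)+h^2\|S\varepsilon\|^2 .
\]
The terms in $\eta$ are covered by \eqref{eq:eta}, and $h_K\|E\nabla_x^2\chi\|_K\lesssim\|E\nabla\chi\|_K$ by (F3). Steps 2 and 3 bound the rest by $C\delta^2$.
\end{proof}

\begin{theorem}[Discrete Carleman estimate]\label{thm:main}
Let $(\phi,\Ob)$ be admissible. There is $c_0>0$ such that, for $\tau_0\le\tau\le c_0h^{-\gamma}$, every Galerkin pair satisfies
\begin{equation}\label{eq:main}
\tau^{3/2}\|Eu\|+\tau^{1/2}\|E\nabla u\|\lesssim\|Ef\|+\tau^{3/2}\|Eu\|_\Ob .
\end{equation}
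In particular, for $Z=\Omega$ this holds for every $u\in V_h$ with $f=-\Delta_hu$.
\end{theorem}
\begin{proof}
The hypothesis reads $\tau(\tau h)^{4p}\le c_0^{4p+1}$. Since $\tau\ge1$, it implies $\tau h\le c_1$ when $c_0$ is small. By Lemma~\ref{lem:R}, the last term of \eqref{eq:gls} is bounded by
\[
C\|Ef\|+C\big((\tau h)^p+\tau^{1/2}(\tau h)^{2p}\big)\tau^{3/2}\|Eu\| .
\]
Both summands in the bracket tend to zero with $c_0$, so the second term is absorbed by the left-hand side.
\end{proof}

\begin{remark}[Comparison with \cite{KJL} and \cite{GS}]
In \cite{KJL} the GLS term is part of the scheme. Here it enters only the analysis, and Theorem~\ref{thm:main} concerns the unmodified Galerkin method. The edge identity and Lemma~\ref{lem:R} each contribute a factor $(\tau h)^p$. The resulting perturbation has size $\tau^2(\tau h)^{2p}$ and must be smaller than the gain $\tau^{3/2}$ in \eqref{eq:carl}. For a nontrapping Helmholtz problem with wave number $k$ the gain is $k$, and the corresponding condition is the preasymptotic threshold $k(kh)^{2p}\le c$ of \cite{GS}.
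\end{remark}

\section{Spectral Inequality and Null Controllability}\label{sec:control}

In this section norms without subscript are taken over $\Omega$. Let $\{\varphi_j\}$ be an orthonormal basis of $V_h$ with $-\Delta_h\varphi_j=\mu_j^2\varphi_j$ and $\mu_j\ge0$. Let $P_\mu$ be the orthogonal projection onto the span of the $\varphi_j$ with $\mu_j\le\mu$.

\begin{theorem}[Spectral inequality]\label{thm:spec}
Let $\omega\subset\Omega$ be open and nonempty. There are $C,c_*>0$, independent of the mesh within a shape-regular family, such that
\begin{equation}\label{eq:spec}
\|u\|\le e^{C\mu}\|u\|_\omega\qquad\text{for all }u\in P_\mu V_h\text{ and }1\le\mu\le\mu_*:=c_*h^{-\gamma}.
\end{equation}
\end{theorem}
\begin{proof}
We follow the harmonic extension method of \cite{JL,LR}, with Theorem~\ref{thm:main} on $\T\times\Omega$. We may assume that $\omega\Subset\Omega$ is a ball. For $u=\sum a_j\varphi_j\in P_\mu V_h$, put
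\[
X(t):=\sum_ja_j\frac{\sinh\mu_jt}{\mu_j}\varphi_j,\qquad Y(t):=\int_0^{\max\{t,0\}}X(s)\,ds,
\]
where the quotient is $t$ if $\mu_j=0$. Then
\[
(\partial_t^2+\Delta_h)X=0,\qquad (\partial_t^2+\Delta_h)Y=\mathbf 1_{t>0}\,u .
\]
For $|t|\le4$, the norms of $Y(t)$, $X(t)$ and $\partial_tX(t)$ are at most $Ce^{4\mu}\|u\|$. Moreover $\|\partial_tX(t)\|\ge\|u\|$ for all $t$.

\emph{Step 1:} Let $M$ and $M'<M$ be the maxima of $\psi_\omega$ over $\overline\Omega$ and $\overline\Omega\setminus\omega$. Set $\psi=\psi_\omega(x)+L\cos(t+1)$, where $L>0$ is so large that $M+L\cos2\le M'+L\cos1$. The critical points of $\psi$ have $t=-1$ or $t=\pi-1$. By Proposition~\ref{prop:carl}, $\phi=e^{\lambda\psi}$ is admissible with $\Ob=(\T\setminus[0,2])\times\Omega$.

Let $\zeta(t)$ be smooth, equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. Regard $\zeta Y$ as a function on $\T\times\Omega$ that vanishes on $\Ob$. It forms a Galerkin pair with
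\[
f=-\zeta\mathbf 1_{t>0}\,u-2\zeta'X-\zeta''Y .
\]
On $[0,2]\times(\Omega\setminus\omega)$ and on $[1,2]\times\Omega$ we have $\psi\le M'+L\cos1$. On the other hand, there are an open interval $J\subset(0,1)$ near $0$ and a ball $\omega_1\Subset\Omega$ around a maximum point of $\psi_\omega$ such that $\inf_{J\times\omega_1}\psi>M'+L\cos1$. There $\partial_t(\zeta Y)=X$. Hence \eqref{eq:main} gives
\begin{equation}\label{eq:s1}
\|X\|_{J\times\omega_1}\lesssim e^{C\tau}\|u\|_\omega+e^{4\mu-c\tau}\|u\| .
\end{equation}

\emph{Step 2:} Fix $t_1\in J$ and set $\psi=\psi_{\omega_1}(x)+L\cos(t-t_1)$. Here $L$ is so large that the minimum of $\psi$ over $|t-t_1|\le1$ exceeds its maximum over $2\le|t-t_1|\le3$. The weight $e^{\lambda\psi}$ is admissible with
\[
\Ob=(J\times\omega_1)\cup\big((\T\setminus[t_1-3,t_1+3])\times\Omega\big).
\]
Let $\zeta=1$ for $|t-t_1|\le2$ and $\zeta=0$ for $|t-t_1|\ge3$. Applying \eqref{eq:main} to $\zeta X$, with $f=-2\zeta'\partial_tX-\zeta''X$, we get
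\begin{equation}\label{eq:s2}
\|u\|\le\|\partial_tX\|_{(t_1-1,t_1+1)\times\Omega}\lesssim e^{C\tau}\|X\|_{J\times\omega_1}+e^{4\mu-c\tau}\|u\| .
\end{equation}

\emph{Step 3:} Take $\tau=N_2\mu$ in \eqref{eq:s2}, with a fixed $N_2$ large enough to absorb the last term. Then $\|u\|\le e^{C_1\mu}\|X\|_{J\times\omega_1}$. Insert \eqref{eq:s1} with $\tau=N_1\mu$, where $N_1$ is large compared with $C_1$, and absorb again. This gives \eqref{eq:spec}. Both values of $\tau$ lie in the range of Theorem~\ref{thm:main} if $c_*$ is small.
\end{proof}

We now consider the finite element heat equation with a control $g$ acting in $\omega$:
\begin{equation}\label{eq:heat}
(\partial_ty,v)+(\nabla y,\nabla v)=(g,v)_\omega\quad\forall v\in V_h,\qquad y(0)=y_0\in V_h .
\end{equation}

\begin{theorem}[Uniform controllability]\label{thm:control}
Let $T>0$, and let $h$ be so small that $\mu_*\ge1$. For every $y_0\in V_h$ there is $g\in L^2((0,T)\times\omega)$ such that
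\[
\|g\|_{(0,T)\times\omega}\le C_T\|y_0\|,\qquad P_{\mu_*}y(T)=0,\qquad \|y(T)\|\le C_T\exp\big(-\tfrac12c_*^2Th^{-2\gamma}\big)\|y_0\|,
\]
where $C_T$ does not depend on the mesh within a shape-regular family.
\end{theorem}
\begin{proof}
We run finitely many steps of the iteration of \cite{LR}, as in \cite{BHL1}. For $1\le\nu\le\mu_*$, $s>0$ and $z\in P_\nu V_h$, Theorem~\ref{thm:spec} gives
\[
s\|e^{s\Delta_h}z\|^2\le\int_0^s\|e^{t\Delta_h}z\|^2dt\le e^{2C\nu}\int_0^s\|e^{t\Delta_h}z\|_\omega^2\,dt .
\]
By duality, any state $y$ can be steered in time $s$ into the kernel of $P_\nu$ by a control of norm at most $s^{-1/2}e^{C\nu}\|y\|$. The new state has norm at most $2e^{C\nu}\|y\|$.

Let $\nu_i=2^{i-I}\mu_*$ for $0\le i\le I$, where $1\le\nu_0<2$. Let $T_i=2^{-i/2}T/16$, so that $\sum_i2T_i\le T/2$. In stage $i$, apply the above control with $\nu=\nu_i$ and $s=T_i$, and then no control for a further time $T_i$. If $y_i$ and $y_{i+1}$ are the states before and after this stage, then
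\[
\|y_{i+1}\|\le2e^{C\nu_i-T_i\nu_i^2}\|y_i\|\le2\exp\big(C2^{i+1}-2^{3i/2}T/16\big)\|y_i\| .
\]
Therefore $\|y_i\|\le C_T\exp(-c_T2^{3i/2})\|y_0\|$, with constants independent of $I$, and the sum of the costs $T_i^{-1/2}e^{C\nu_i}\|y_i\|$ is at most $C_T\|y_0\|$. After stage $I$ the state lies in the kernel of $P_{\mu_*}$. The remaining time is at least $T/2$, and free evolution contributes the factor $e^{-T\mu_*^2/2}$.
\end{proof}

\section{Sharpness of the Range}\label{sec:sharp}

Let $Z=\Omega=\T^d$, $\phi=e^{\lambda\sin x_1}$ and $\Ob=\{|\cos x_1|<\frac12\}$, with $\lambda\ge1$ fixed so large that $(\phi,\Ob)$ is admissible. One jump in the mesh spacing is enough to break the Carleman estimate.

\begin{theorem}\label{thm:sharp}
Let $d\ge2$ and $p\ge1$. There are $c_2,C_2,c>0$ with the following property. If $\tau h\le c_2$ and $\tau(\tau h)^{4p}\ge C_2$, there are a tensor-product mesh with all spacings in $[h/4,h]$ and a nonzero function $u$ in its $\mathbb Q_p$ space such that $u=0$ on $\Ob$ and
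\begin{equation}\label{eq:sharp}
\|E\Delta_hu\|\lesssim\exp\big(-c\,\tau(\tau h)^{4p}\big)\,\tau^{3/2}\|Eu\| .
\end{equation}
Hence \eqref{eq:main} cannot hold with a uniform constant on any range $\tau\le\tau_1(h)$ with $h^\gamma\tau_1(h)\to\infty$.
\end{theorem}
\begin{proof}
Put $\epsilon:=(\tau h)^{2p}$. We take $c_2$ small and $C_2$ large, so that $\tau h$ is small and $\tau\epsilon^2$ is large.

\emph{Step 1: separation of variables.} Use uniform meshes in $x_2,\dots,x_d$, and let $n=\lceil\tau\phi'(0)\rceil$. Interpolate the trigonometric polynomials of degree at most $n$ and apply the min-max principle. This shows that the discrete Laplacian in $x_2$ has an eigenfunction $\Theta$ with eigenvalue $k^2$, where $n\le k\le n(1+Cnh)$. Thus $k/\tau$ is close to $\phi'(0)$. For a function $\tilde U$ in the finite element space $V_h^1$ of the variable $x_1$, and $u=\tilde U(x_1)\Theta(x_2)$, we have $-\Delta_hu=g(x_1)\Theta(x_2)$. Here $g\in V_h^1$ is defined by
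\[
(g,v)=q(\tilde U,v):=\int(\tilde U'v'+k^2\tilde Uv)\,dx_1\qquad\forall v\in V_h^1 .
\]
The problem is now one-dimensional.

\emph{Step 2: the discrete decay rate.} This is the dispersion relation of \cite{Ain} at imaginary wave number, and we derive what we need. Consider an element of length $s\in\{h/2,h\}$ and let $z=ks$. The minimum of $q(V,V)$ over the polynomials of degree at most $p$ on this element with end values $V_0,V_1$ is
\begin{equation}\label{eq:cond}
\frac1{4s}\big(\alpha(V_0+V_1)^2+\beta(V_1-V_0)^2\big).
\end{equation}
Here $\alpha$ and $\beta$ are the minima of $\int_{-1/2}^{1/2}(V'^2+z^2V^2)\,dy$ for the end values $(1,1)$ and $(-1,1)$. Over $H^1$ the minimizers are $\cosh(zy)/\cosh(z/2)$ and $\sinh(zy)/\sinh(z/2)$, with energies $\alpha_0=2z\tanh(z/2)$ and $\beta_0=2z\coth(z/2)$. The excesses $\alpha-\alpha_0$ and $\beta-\beta_0$ are the squared energy distances from these functions to the polynomials with the same end values.

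Let $a_p>0$ be the corresponding squared distance for $y^{p+1}/(p+1)!$ in the $H^1$ seminorm. Taylor expansion gives, up to $O(z^{2p+2})$,
\[
\Big(\frac\alpha{\alpha_0},\frac\beta{\beta_0}\Big)=(1+a_pz^{2p},\,1)\ \text{ for odd }p,\qquad \Big(\frac\alpha{\alpha_0},\frac\beta{\beta_0}\Big)=(1,\,1+a_pz^{2p})\ \text{ for even }p .
\]
Define $\kappa$ by $\tanh^2(\kappa s/2)=\alpha/\beta$, and let $N=\sqrt{\alpha\beta}/(2s)\simeq k$. Then
\begin{equation}\label{eq:kappa}
\kappa=k\Big(1+(-1)^{p+1}\tfrac12a_p(ks)^{2p}+O\big((ks)^{2p+2}\big)\Big).
\end{equation}
Let $V$ be the elementwise minimizer with nodal values $V_i$. By \eqref{eq:cond}, an element contributes $\big((\alpha+\beta)V_i+(\alpha-\beta)V_{i\pm1}\big)/(4s)$ to the Galerkin equation at its endpoint $x_i$. For $V_i=e^{-\kappa x_i}$, the element to the right of $x_i$ contributes $NV_i$ and the element to the left contributes $-NV_i$. For $V_i=e^{\kappa x_i}$ the signs are reversed.

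\emph{Step 3: a localized solution.} By \eqref{eq:kappa}, we can order $\{s_-,s_+\}=\{h/2,h\}$ so that the corresponding rates satisfy $0<\kappa_+-\kappa_-\simeq\tau\epsilon$. On $[-\frac14,\frac14]$ the function $\phi'$ is strictly increasing. Hence there is $x_*$ in this interval with $\tau\phi'(x_*)=(\kappa_++\kappa_-)/2$.

Write $y=x_1-x_*$ and multiply $E$ by a constant so that $E(x_*)=1$. Put a node at $y=0$, and use the spacing $s_\pm$ for $0\le\pm y\le\frac12$. Complete the mesh of $\T$ with spacings in $[h/4,h]$. On $|y|\le\frac12$, let $U$ be the elementwise minimizer with the nodal values
\[
e^{-\kappa_+y}\quad(y\ge0),\qquad Ae^{-\kappa_-y}+Be^{\kappa_-y}\quad(y\le0),
\]
where $A+B=1$ and $A-B=N_+/N_-$. By Step 2, $q(U,v)=0$ for all $v\in V_h^1$ supported in $|y|\le\frac14$, and $|A|+|B|\lesssim1$.

Let $m(y):=e^{-\kappa_\pm y}$ for $\pm y\ge0$. Formula \eqref{eq:cond} and the equivalence of norms on polynomials give, on each element,
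\begin{equation}\label{eq:env}
\|U'\|_K+\tau\|U\|_K\lesssim\tau\|m\|_K,\qquad\text{and}\qquad \|U\|_K\gtrsim\|m\|_K\ \text{ if }K\subset\{y\ge0\}.
\end{equation}
By the choice of $x_*$, we have $\log(Em)=-\frac12(\kappa_+-\kappa_-)|y|+O(\tau y^2)$. Taking $\ell=c_3\epsilon$ with a small fixed $c_3$, we conclude that
\begin{equation}\label{eq:Em}
e^{-C\tau\epsilon|y|}\le Em\le e^{-c\tau\epsilon|y|}\qquad\text{for }|y|\le4\ell .
\end{equation}
Since $\tau\epsilon^2$ is large, $\ell\ge1/(\tau\epsilon)\ge1/\tau\ge h/c_2$.

\emph{Step 4: cutoff.} Let $\zeta=1$ for $|y|\le2\ell$ and $\zeta=0$ for $|y|\ge3\ell$, with $|\zeta^{(j)}|\lesssim\ell^{-j}$. Set $\tilde U=J_h(\zeta U)$, which vanishes on $\Ob$. For $v\in V_h^1$ we have $q(U,J_h(\zeta v))=0$, and hence
\[
q(\tilde U,v)=q(\tilde U-\zeta U,v)+q\big(U,\zeta v-J_h(\zeta v)\big)-\int(2\zeta'U'+\zeta''U)v .
\]
Only elements inside $\{\ell\le|y|\le4\ell\}$ contribute. By (F3) and (F4) with $\sigma=1/\ell\le\tau$, each contributes at most $C\ell^{-1}(\|U'\|_K+\tau\|U\|_K)\|v\|_K$. Thus \eqref{eq:env} and \eqref{eq:Em} give
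\[
|(g,v)|\lesssim\tau\ell^{-1/2}e^{-c\tau\epsilon\ell}\|E^{-1}v\| .
\]
Choose $v=J_h(E^2g)$. The first bound of Lemma~\ref{lem:super} shows that $\|Eg\|^2\lesssim(g,v)$ and $\|E^{-1}v\|\lesssim\|Eg\|$, so
\[
\|Eg\|\lesssim\tau\ell^{-1/2}e^{-c\tau\epsilon\ell}.
\]
On the other hand, \eqref{eq:env} and \eqref{eq:Em} give $\|E\tilde U\|^2\gtrsim\int_0^\ell e^{-2C\tau\epsilon y}dy\gtrsim1/(\tau\epsilon)$. Therefore
\[
\frac{\|Eg\|}{\tau^{3/2}\|E\tilde U\|}\lesssim(\epsilon/\ell)^{1/2}e^{-c\tau\epsilon\ell}\lesssim e^{-cc_3\tau\epsilon^2},
\]
which is \eqref{eq:sharp}. For the last assertion, choose $\tau\le\tau_1(h)$ with $h^\gamma\tau\to\infty$ and $\tau h\to0$.
\end{proof}

\section{Conclusion}\label{sec:concl}

Finite element functions on an arbitrary shape-regular mesh satisfy the elliptic Carleman estimate for $\tau\le c\,h^{-4p/(4p+1)}$, and no larger range holds for all such meshes. The proof compares the discrete function with a continuous one through an edge identity, a GLS functional and a simultaneous approximant. It yields the spectral inequality and the controllability of the finite element heat equation with an exponentially small remainder.

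Our counterexample concerns the Carleman estimate itself, and it uses $\mathbb Q_p$ elements. It leaves open whether the spectral inequality holds up to frequencies $c/h$ on every shape-regular mesh, as it does for finite differences on regular grids. Parabolic and hyperbolic weights, variable coefficients and nonconvex polytopes are not treated here.

\appendix
\section{Proof of Proposition~\ref{prop:carl}}\label{app}

Let $\phi=e^{\lambda\psi}$, $W=EU$, $G=E\Delta U$ and $\theta=\lambda^2\phi|\nabla\psi|^2$. Then $M_1+M_2=G-\tau\theta W$, where
\[
M_1=\Delta W+\tau^2|\nabla\phi|^2W,\qquad M_2=-2\tau\nabla\phi\cdot\nabla W-\tau(\Delta\phi+\theta)W .
\]
Rellich's identity holds for $H^2$ functions on a Lipschitz domain, and $\nabla W=(\partial_nW)n$ on $\partial Z$. Integration by parts therefore gives
\begin{align*}
(M_1,M_2)={}&\tau\int_Z\big(2\phi''(\nabla W,\nabla W)+\theta|\nabla W|^2\big)+\tau^3\int_Z\big(2\phi''(\nabla\phi,\nabla\phi)-\theta|\nabla\phi|^2\big)W^2\\
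&-\tau\int_{\partial Z}\partial_n\phi\,|\partial_nW|^2-\frac\tau2\int_Z\Delta(\Delta\phi+\theta)\,W^2 .
\end{align*}
The boundary term is nonnegative. Since $\phi''=\lambda^2\phi\,\nabla\psi\otimes\nabla\psi+\lambda\phi\,\psi''$, we have
\begin{align*}
2\phi''+\theta I&\ge\lambda^2\phi\big(|\nabla\psi|^2-C/\lambda\big)I,\\
2\phi''(\nabla\phi,\nabla\phi)-\theta|\nabla\phi|^2&\ge\lambda^4\phi^3|\nabla\psi|^2\big(|\nabla\psi|^2-C/\lambda\big).
\end{align*}
Let $\Ob_0\Subset\Ob$ be a neighborhood of the critical set of $\psi$. Fix $\lambda$ so large that both right-hand sides are uniformly positive outside $\Ob_0$. Since $2(M_1,M_2)\le\|G-\tau\theta W\|^2$, we obtain for large $\tau$
\[
\tau\|W\|_{1,\tau}^2\lesssim\|G\|^2+\tau\|\nabla W\|_{\Ob_0}^2+\tau^3\|W\|_{\Ob_0}^2 .
\]
Finally, let $\zeta\in C_c^\infty(\Ob)$ equal $1$ on $\Ob_0$. Testing $M_1+M_2=G-\tau\theta W$ with $\zeta^2W$ gives $\|\zeta\nabla W\|^2\lesssim\tau^2\|W\|_\Ob^2+\tau^{-2}\|G\|^2$, and \eqref{eq:carl} follows. \qed

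\end{document}
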